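\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{corollary}[lemma]{{\sc Corollary}}
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{{\sc Remark}}
\numberwithin{equation}{section}

\def\BA{{\mathbb A}}\def\BC{{\mathbb C}}\def\BR{{\mathbb R}}\def\BZ{{\mathbb Z}}
\def\kk{{\Bbbk}}
\def\CA{{\mathcal A}}\def\CB{{\mathcal B}}\def\CC{{\mathcal C}}\def\DD{{\mathcal D}}
\def\CE{{\mathcal E}}\def\CK{{\mathcal K}}\def\CM{{\mathcal M}}\def\CN{{\mathcal N}}
\def\CO{{\mathcal O}}\def\CY{{\mathcal Y}}
\def\pp{{\mathsf p}}\def\ad{{\rm ad}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}
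\title[Quantized partial flag manifolds]
{Differential operators on quantized partial flag manifolds and derived localization at singular parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the sheaf of twisted differential operators on a quantized partial flag manifold is a direct summand of a tilting generator of finite rank. The parabolic subgroup, the parameter $q$, the twist and the characteristic are arbitrary. The twisted $D$-modules are therefore derived equivalent to the modules over an algebra which has the global differential operators as a corner. This strengthens Tanisaki's vanishing theorem, and gives a form of his derived equivalence which needs no regularity condition.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR} proved a derived Beilinson--Bernstein equivalence for Lie algebras in positive characteristic. Its analogue for quantum groups at roots of unity was studied by Backelin and Kremnizer \cite{BK} and by Tanisaki \cite{T2}, \cite{T3}.

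Let $G$ be a simply-connected simple group with maximal torus $H$ and Weyl group $W$. Let $\zeta\in\BC^\times$ have odd order $\ell>1$, prime to the order of the center of $G$, and prime to $3$ in type $G_2$. For $t\in H$ let $\DD_{\CB_\zeta,t}$ be the sheaf of twisted differential operators on the quantized flag manifold, and let $U_{\zeta,t}$ be the corresponding central reduction of the De Concini--Kac algebra. The main theorem of \cite{T3} says that
\begin{equation}\label{eq:T1}
R\Gamma(\CB_\zeta,\DD_{\CB_\zeta,t})\cong U_{\zeta,t}
\end{equation}
if $\ell$ is a prime power and $t^\ell$ has finite order prime to $\ell$. If $t$ is also regular, that is, $|W\bullet t|=|W|$ for the twisted action of $W$, then
\begin{equation}\label{eq:T2}
D^b(\Mod_{\rm coh}(\DD_{\CB_\zeta,t}))\cong D^b(\Mod_f(U_{\zeta,t})).
\end{equation}
In type $A$ the prime power condition was removed in \cite{TK}.

Regularity is a serious restriction. There is no regular $t$ with $t^\ell=1$ when $\ell$ is smaller than the Coxeter number. Moreover, the stabilizer of $t$ need not be a parabolic subgroup of $W$, so the treatment of singular characters known for Lie algebras does not carry over (see the introduction of \cite{T4}). In this paper we treat all $t$ at once, on all partial flag manifolds, by enlarging the algebra of global sections.

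\subsection{}
Let $\kk$ be an algebraically closed field and let $q\in\kk^\times$. Let $J$ be a subset of the index set $I$ of the simple roots, with parabolic subgroup $P_J$ and Levi subgroup $L_J$. Let $t\in H(\kk)$ satisfy $\alpha_j(t)=1$ for $j\in J$.

In \ref{ss:Dmod} we define the category $\Mod(\DD_{J,t})$ of $t$-twisted $D$-modules on the quantized $G/P_J$. The definition is modelled on \cite{BK}, \cite{BK2}, and corresponds to the ad-finite part of the quantized enveloping algebra. For $J=\emptyset$ the equivariant $\CO$-module underlying $\DD_{J,t}$ is the sheaf ${}^f\DD_{\CB_\zeta,t}$ of \cite[Section 7]{T3}. A finite-dimensional $P_J$-module $E$ gives a $D$-module $\DD_{J,t}(E)$, induced from the vector bundle with fiber $E$. We call a complex \emph{perfect} if it lies in the thick subcategory generated by the $\DD_{J,t}(E)$.

\begin{theorem}\label{thm:main}
For all $\kk$, $q$, $J$, $t$ as above there is an object $\CE$ of $\Mod(\DD_{J,t})$ with the following properties. Set $A=\End(\CE)^{\rm op}$.
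\begin{itemize}
\item[(i)] $\DD_{J,t}$ is a direct summand of $\CE$, and $\CE$ has a finite filtration with quotients $\DD_{J,t}(E)$, where the $E$ are finite-dimensional tilting $L_J$-modules.
\item[(ii)] $\Ext^j(\CE,\CE)=0$ for $j>0$. In particular, $\DD_{J,t}$ has no higher cohomology.
\item[(iii)] The functor $R\Hom(\CE,\bullet)$ gives an equivalence
\[
D^b(\Mod(\DD_{J,t}))\cong D^b(\Mod(A)).
\]
It also identifies the unbounded derived categories, and the categories of perfect complexes.
\item[(iv)] If the quantized coordinate algebra of $G$ has finite global dimension, so does $A$.
\end{itemize}
\end{theorem}

The hypothesis of (iv) holds for $q=1$. Over $\BC$ it holds for transcendental $q$ by \cite{GZ}, and for the roots of unity $\zeta$ above by \cite{BG}. One cannot always take $\CE=\DD_{J,t}$ (Remark \ref{rem:need}).

If $e\in A$ is the projection to $\DD_{J,t}$, then $eAe$ is the space of global sections of $\DD_{J,t}$. For $J=\emptyset$ it is determined by the following statement, which is \cite[Conjecture 6.9]{T3}. We write $B$ for the negative Borel subgroup.

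\begin{theorem}\label{thm:Borel}
For any commutative $\BZ[q,q^{-1}]$-algebra $R$ the natural morphism
\[
\CO_R(G)_\ad\otimes_{\CO_R(H)^{W\bullet}}\CO_R(H)\to R\Ind_B^G(\CO_R(B)_\ad)
\]
is an isomorphism.
\end{theorem}

By the reductions in \cite[Sections 7 and 8.1]{T3} it follows that \eqref{eq:T1}, and \eqref{eq:T2} for regular $t$, need neither the prime power condition nor the condition on the order of $t^\ell$.

\subsection{}
For $q=1$ and $t=1$ our category is that of quasi-coherent sheaves on $G\times^{P_J}N_J$, where $N_J$ is the unipotent radical of $P_J$. Thus we obtain the following.

\begin{corollary}
In every characteristic the variety $G\times^{P_J}N_J$ carries a $G$-equivariant tilting bundle which has the structure sheaf as a direct summand.
\end{corollary}

In good characteristic this variety is $T^*(G/P_J)$. Tilting bundles on it were constructed in characteristic zero or large characteristic in \cite{Kal}, \cite{BM} (see also \cite{Pr}). The algebra $A$ is a quantum analogue of the noncommutative Springer resolution of \cite{BM}.

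\subsection{}
We first prove a vanishing theorem for $B$, using a quantum version of the excellent filtrations of Joseph, Polo, van der Kallen and Mathieu (see \cite{vdK}, \cite{Ma}). We then regard $\CO(B)_\ad$ as a Yetter--Drinfeld module, as in Gaitsgory's description of the mixed quantum group \cite{Ga}. Ordering the weights by their distance from a real point $\xi$, we define a class $\CA_\xi$ of complexes of such modules. We show that it varies monotonically with $\xi$ and is stable under tensoring with dual Weyl modules. The object $\CE$ is obtained by taking $\xi$ near the half sum of the positive roots of $L_J$.

This is modelled on Bezrukavnikov's exotic sheaves \cite{Be}, \cite{MR}, on their parabolic version \cite{AR}, \cite{ACR}, and on the braid group action and its positivity \cite{BR}, \cite{BM}. The construction of the tilting objects follows Ringel's method of universal extensions.

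We do not prove that $A$ is Noetherian, so Theorem \ref{thm:main} is stated for all modules and for perfect complexes rather than for coherent modules. Nor do we determine, for $J\ne\emptyset$, the $t$ for which $\CE=\DD_{J,t}$ is possible.

\subsection{}
Derived categories are taken with their dg enhancements, so that cones are functorial. An object is \emph{built from} a finite list of objects if it is an iterated extension of them in some order. For a complex $K$ of vector spaces, $K\leqq0$ means $H^j(K)=0$ for $j>0$. We write $a\mapsto a_1\otimes a_2$ for a comultiplication, $x\mapsto x_0\otimes x_1$ for a coaction, and $S$ for the antipode.

\section{Quantized coordinate algebras}
\subsection{}
We use the notation of \cite[Sections 2--4]{T3}, except that $\Lambda$ is the weight lattice and $B=B^-$. In particular $\BA=\BZ[q,q^{-1}]$. Let $\varpi_i$ be the fundamental weights and $|\cdot|$ the $W$-invariant norm on $\Lambda_\BR$. We write $\mu\leqq\nu$ if $\nu-\mu\in Q^+$, and set $n_0=|\Delta^+|$. For $J\subset I$ let $\Delta_J$, $W_J$, $\rho_J$ be the root system, the Weyl group and the half sum of positive roots of $L_J$. We take $P_J\supset B$, and set $B_J=B\cap L_J$.

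Until Section \ref{sec:Borel} we work over $\kk$. If $K$ is one of these groups, $\CO(K)$ is its quantized coordinate algebra. A \emph{$K$-module} is a right $\CO(K)$-comodule, that is, an integrable module over the Lusztig form. We regard $L_J$-modules as $P_J$-modules. Since $S^2$ is inner, the two duals of a finite-dimensional module $E$ are isomorphic, and we denote both by $E^*$.

We use the following standard facts (see \cite{APW}, and \cite{RH}, \cite{Wo} for arbitrary $q$): the tensor identity, Kempf's vanishing theorem for $G$ and $L_J$, the highest weight structure on $L_J$-modules, and $R^j\Ind_B^G=0$ for $j>n_0$. A $G$-module is \emph{good} if it has a finite filtration by dual Weyl modules $\nabla(\lambda)$. The regular module $\CO(G)$ is an increasing union of good submodules \cite[Proposition 3.3]{T3}.

For a complex $X$ of $B$-modules and $\nu\in\Lambda$ we set
\[
h_\nu(X)=R\Hom_B(\kk_\nu,X).
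\]
The standard resolution \cite[Section 4.2]{T3} shows that
\begin{equation}\label{eq:h}
\dim h_\nu(\kk_\mu)<\infty,\qquad h_\mu(\kk_\mu)=\kk,\qquad h_\nu(\kk_\mu)=0\ \text{ unless }\nu\geqq\mu.
\end{equation}

\subsection{}
The Hopf subalgebras $\CO(L_J)\subset\CO(P_J)$ and $\CO(H)\subset\CO(B_J)\subset\CO(B)$ are retracts. Taking coinvariants we obtain subalgebras $\CN^J$, $\CN_J$ such that multiplication, in either order, gives
\begin{equation}\label{eq:free}
\begin{gathered}
\CO(P_J)=\CN^J\otimes\CO(L_J),\qquad \CO(B)=\CN^J\otimes\CO(B_J),\\
\CO(B_J)=\CN_J\otimes\CO(H).
\end{gathered}
\end{equation}
For the adjoint action of $H$ they have the characters of the symmetric algebras on $\Delta^+\setminus\Delta_J$ and $\Delta_J^+$ respectively.

By the dual PBW basis and the Levendorskii--Soibelman relations (see \cite[38.2]{L}, \cite{DP}), $\CN_J$ has a filtration whose graded algebra is a $q$-polynomial ring on generators of weights $\beta\in\Delta_J^+$. The Koszul complex of that ring gives
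\begin{equation}\label{eq:Tor}
\parbox{0.8\textwidth}{$\Tor_r^{\CN_J}(\kk,\kk)$ is finite-dimensional, and its weights are sums of $r$ distinct elements of $\Delta_J^+$.}
\end{equation}

\subsection{}\label{ss:braid}
Fix a root of $q$ so that $q^{(\lambda,\mu)}$ is defined for $\lambda,\mu\in\Lambda$. Among the two braidings of $G$-modules \cite[Chapter 32]{L}, let
\[
c_{N,V}:N\otimes V\to V\otimes N
\]
be the one whose formula involves only the negative Borel part acting on $N$ and the positive Borel part acting on $V$. The formula makes sense in two further cases:
\begin{itemize}
\item[(a)] $N$ is a $P_J$-module and $V$ is a $G$-module;
\item[(b)] $N$ is an $L_J$-module and $V$ is a $P_J$-module.
\end{itemize}
Since $\CO(G)\to\CO(P_J)$ is surjective, every $P_J$-module is a subquotient of a $G$-module. Hence in both cases $c_{N,V}$ is an isomorphism of $P_J$-modules, natural and multiplicative in each variable. In particular, $G$-modules and the modules $\kk_\lambda$ commute with all $B$-modules under the tensor product.

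\subsection{}\label{ss:rank1}
Fix $i\in I$ and write $\alpha=\alpha_i$, $s=s_i$, $P=P_{\{i\}}$. For a complex $N$ of $B$-modules let $DN=D_iN$ be $R\Ind_B^PN$ restricted to $B$, and define $CN$ by the triangle $CN\to DN\to N$. For finite-dimensional $N$ set $D^\vee N=(DN^*)^*$ and $C^\vee N=(CN^*)^*$. Frobenius reciprocity and the tensor identity give
\begin{equation}\label{eq:adj}
h_\mu(DX)\cong R\Hom_B(D^\vee\kk_\mu,X),\qquad h_\mu(CX)\cong R\Hom_B(C^\vee\kk_\mu,X).
\end{equation}
Let $[\mu,s\mu]$ be the $\alpha$-string from $\mu$ to $s\mu$. A reversed bracket means that the end point is omitted. Set $n=(\mu,\alpha^\vee)$. By the rank one computation \cite[Section 4]{APW} each complex below has cohomology in one degree only, with the listed weights, each of multiplicity one.
\[
\begin{array}{l|ll|ll}
C\kk_\mu & n\geqq0: & ]\mu,s\mu],\ \text{degree }0 & n<0: & [\mu,s\mu[,\ \text{degree }1\\
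D\kk_{\mu-\alpha} & n>0: & ]\mu,s\mu[,\ \text{degree }0 & n\leqq0: & [\mu,s\mu],\ \text{degree }1\\
D^\vee\kk_\mu & n\leqq0: & [\mu,s\mu],\ \text{degree }0 & n>0: & ]\mu,s\mu[,\ \text{degree }-1\\
C^\vee\kk_\mu & n\leqq0: & ]\mu,s\mu],\ \text{degree }0 & n>0: & [\mu,s\mu[,\ \text{degree }-1\\
D^\vee\kk_{\mu+\alpha} & n<0: & ]\mu,s\mu[,\ \text{degree }0 & n\geqq0: & [\mu,s\mu],\ \text{degree }-1
\end{array}
\]

\section{Excellent filtrations}
\subsection{}
For $\lambda\in\Lambda^+$ and $w\in W$ let $V_w(\lambda)\subset\Delta(\lambda)$ be the Demazure module, generated under the positive Borel part by the extremal vector of weight $w\lambda$. Its contravariant dual $\Pi(w\lambda)$ is a $B$-module with the same weights. We have $\Pi(\lambda)=\kk_\lambda$ and $\Pi(w_0\lambda)=\nabla(\lambda)$.

By Kashiwara \cite{Kas}, $V_w(\lambda)$ is spanned by a subset of the canonical basis, the Demazure crystal. This subset meets each $i$-string in the whole string, in its top element, or not at all. As shown in \cite[Sections 3 and 5]{RH}, this implies
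\begin{equation}\label{eq:Dem}
D_i\Pi(\mu)\cong
\begin{cases}\Pi(s_i\mu)&\text{if }(\mu,\alpha_i^\vee)\geqq0,\\ \Pi(\mu)&\text{otherwise.}\end{cases}
\end{equation}
A $B$-module is \emph{excellent} if it has a finite filtration with quotients $\Pi(\mu)$.

\begin{lemma}\label{lem:exc}
If $N$ is excellent, $\lambda\in\Lambda^+$ and $V$ is good, then $N\otimes\kk_\lambda$ and $N\otimes V$ are excellent.
\end{lemma}
\begin{proof}
For the first assertion we follow Joseph \cite{Jo}. Let $v_\lambda$ be the highest weight vector. The canonical basis of $\Delta_\BA(\nu)\otimes\Delta_\BA(\lambda)$ \cite[27.3]{L} contains $b\otimes v_\lambda$ for every canonical basis element $b$ of $\Delta_\BA(\nu)$, because the quasi-$R$-matrix fixes these vectors. Hence $V_w(\nu)\otimes v_\lambda$ is spanned by a subset of this basis. By \cite{LLM}, \cite{Jo} this subset is a disjoint union of Demazure crystals.

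By \cite[27.1.7, 27.1.8]{L} the tensor product has a filtration compatible with the basis, whose quotients are Weyl modules with their canonical bases. The induced filtration of $V_w(\nu)\otimes v_\lambda$ therefore has Demazure modules as quotients. Specializing and dualizing, we see that $\Pi(w\nu)\otimes\kk_\lambda$ is excellent.

For the second assertion write $\Pi(\mu)=D_{i_1}\cdots D_{i_r}\kk_\nu$ with $\nu\in\Lambda^+$. Then $\Pi(\mu)\otimes V\cong D_{i_1}\cdots D_{i_r}(V\otimes\kk_\nu)$. Here $V\otimes\kk_\nu$ is excellent, and the $D_i$ preserve excellent modules by \eqref{eq:Dem}.
\end{proof}

\begin{lemma}\label{lem:orth}
We have $h_\mu(\Pi(\mu))=\kk$, and $h_\nu(\Pi(\mu))=0$ if $\nu\ne\mu$ and $|\nu|\leqq|\mu|$.
\end{lemma}
\begin{proof}
For dominant $\mu$ this follows from \eqref{eq:h}, since $\nu>\mu$ implies $|\nu|>|\mu|$. Assume it for $\mu$, and let $(\mu,\alpha_i^\vee)>0$ and $|\nu|\leqq|\mu|$. Then $h_\nu(\Pi(s_i\mu))=R\Hom_B(D_i^\vee\kk_\nu,\Pi(\mu))$. All weights of $D_i^\vee\kk_\nu$ have norm at most $|\mu|$. The weight $\mu$ occurs only for $\nu=s_i\mu$, and then once and in degree $0$.
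\end{proof}

\subsection{}
\begin{proposition}\label{prop:B}
For $V$ good and $\lambda\in\Lambda^+$ we have
\[
H^j(B,\CO(B)_\ad\otimes V\otimes\kk_\lambda)=0\qquad(j>0).
\]
\end{proposition}
\begin{proof}
Order $\Lambda$ totally, first by $|\mu|$ and then by $-(\mu,\rho)$, and denote this order by $\prec$. The weights of $\Pi(\mu)$ other than $\mu$ precede $\mu$. For a $B$-module $N$ let $N_{\preceq\mu}$ be the largest submodule with weights $\preceq\mu$, and define $N_{\prec\mu}$ similarly.

By Lemma \ref{lem:orth}, $\Pi(\mu)$ has socle $\kk_\mu$, and $\Ext^1(\Pi(\nu),\Pi(\mu))=0$ for $\nu\preceq\mu$. So for excellent $N$ the quotient $N_{\preceq\mu}/N_{\prec\mu}$ is a direct sum of copies of $\Pi(\mu)$. The same holds for the injective hull of $\kk_\nu$. Indeed, it is the increasing union of the modules $\nabla(r\rho)\otimes\kk_{\nu+r\rho}$ for $r\gg0$, which are excellent by Lemma \ref{lem:exc}.

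Thus the $B$-modules form a highest weight category in the sense of \cite{CPS}, with costandard objects $\Pi(\mu)$. Let $\Sigma(\mu)$ be the standard objects. They are finite-dimensional, and $\Ext^j(\Sigma(\mu),N)=0$ for $j>0$ and excellent $N$. For the regular module we have
\[
\CO(B)_{\preceq\mu}/\CO(B)_{\prec\mu}\cong\Pi(\mu)\otimes\Hom_B(\Sigma(\mu),\CO(B))\cong\Pi(\mu)\otimes\Sigma(\mu)^*,
\]
and by functoriality this is an isomorphism of bimodules. Hence $\CO(B)_\ad$ has an exhaustive filtration with quotients $\Pi(\mu)\otimes\Sigma(\mu)^*$. By \ref{ss:braid},
\[
H^j(B,\Pi(\mu)\otimes\Sigma(\mu)^*\otimes V\otimes\kk_\lambda)\cong\Ext^j_B(\Sigma(\mu),\Pi(\mu)\otimes V\otimes\kk_\lambda).
\]
This vanishes for $j>0$ by Lemma \ref{lem:exc}. Since cohomology commutes with direct limits, we are done.
\end{proof}

\section{Yetter--Drinfeld modules}
\subsection{}\label{ss:YD}
Let $\CY(P_J)$ be the category of $P_J$-modules $X$ equipped with a left action of $\CO(P_J)$ such that the coaction satisfies
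\begin{equation}\label{eq:YD}
ax\mapsto a_2x_0\otimes a_3x_1S^{-1}(a_1).
\end{equation}
Giving such an action is equivalent to giving isomorphisms of $P_J$-modules $b_{N,X}:N\otimes X\to X\otimes N$, natural and multiplicative in the $P_J$-module $N$. The correspondence is $b_{N,X}(n\otimes x)=n_1x\otimes n_0$. In particular $\CY(P_J)$ is a braided monoidal category.

By \ref{ss:braid}(a) every $G$-module $V$ is an object of $\CY(P_J)$, with $b_{N,V}=c_{N,V}$, and the action on it factors through $\CO(B)$. By \ref{ss:braid}(b) the module $\kk_\lambda$ is an invertible object of $\CY(B)$, with $b_{N,\kk_\lambda}=c_{\kk_\lambda,N}^{-1}$.

Let $E$ be an $L_J$-module, $N$ a $P_J$-module and $X\in\CY(P_J)$. Let $u$ be either $b_{E,X}$ or $c_{E,X}$. The naturality of $b_{\bullet,X}$, respectively of $c_{E,\bullet}$, gives
\begin{equation}\label{eq:YB}
(b_{N,X}\otimes1)(1\otimes u)(c_{E,N}\otimes1)=(1\otimes c_{E,N})(u\otimes1)(1\otimes b_{N,X})
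\end{equation}
on $E\otimes N\otimes X$.

The forgetful functor to $P_J$-modules has the exact left adjoint $F_{P_J}(E)=\CO(P_J)\otimes E$, with coaction determined by \eqref{eq:YD}. Hence injective objects of $\CY(P_J)$ are injective $P_J$-modules, and
\[
R\Hom(F_{P_J}(E),X)=R\Hom_{P_J}(E,X).
\]
By adjunction, $F_{P_J}(E)\otimes V\cong F_{P_J}(E\otimes V)$ for finite-dimensional $V\in\CY(P_J)$.

Set $M(\mu)=F_B(\kk_\mu)$. Then $M(0)=\CO(B)_\ad$, $M(\mu)\otimes\kk_\lambda\cong M(\mu+\lambda)$ and $h_\mu=R\Hom(M(\mu),\bullet)$. By \eqref{eq:YB} the maps $c_{\kk_\lambda,X}^{-1}b_{\kk_\lambda,X}$ are natural automorphisms of $X\in\CY(B)$. They make $\CY(B)$ linear over $\CO(H)$. The weights of $M(\mu)$ are $\geqq\mu$, its weight spaces are free of finite rank over $\CO(H)$, and the rank is one in weight $\mu$. Thus \eqref{eq:h} gives
\begin{equation}\label{eq:exc}
\parbox{0.8\textwidth}{$h_\nu(M(\mu))$ is a perfect complex over $\CO(H)$; it is $\CO(H)$ for $\nu=\mu$, and it vanishes unless $\nu\geqq\mu$.}
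\end{equation}

\subsection{}
We use the notation of \ref{ss:rank1}, and set $\varpi=\varpi_i$. The functor
\[
\pi^*=\CO(B)\otimes_{\CO(P)}(\bullet):\CY(P)\to\CY(B)
\]
sends $F_P(E)$ to $F_B(E)$. Hence its right adjoint $\pi_*$ is $\Ind_B^P$ on underlying modules.

Let $f\in\CO(P)$ be the off-diagonal matrix coefficient of the two-dimensional module $\Ind_B^P\kk_\varpi$ which vanishes on $B$. It is not a zero divisor, and
\[
\ker(\CO(P)\to\CO(B))=f\CO(P)=\CO(P)f.
\]
For the Levi subgroup this is read off from the presentations of the quantized coordinate algebras of $SL_2$ and $GL_2$. It follows for $P$ by \eqref{eq:free}. In particular the derived functors $L\pi^*$ and $R\pi_*$ preserve bounded complexes. We define $\Phi$ on $D^b(\CY(B))$ by the triangle of the counit
\[
\Phi X\to L\pi^*R\pi_*X\to X.
\]

\begin{lemma}\label{lem:Phi}
Let $N$ be a $B$-module and $X\in D^b(\CY(B))$. There are triangles
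\begin{gather}
F_B(CN)\to\Phi F_B(N)\to F_B(D(N\otimes\kk_{-\alpha}))[1],\label{eq:tri1}\\
CX\to\Phi X\to DX\otimes\kk_{-\alpha}[1],\label{eq:tri2}
\end{gather}
the first in $D^b(\CY(B))$ and the second of complexes of $B$-modules. Moreover, $\Phi(X\otimes V)\cong\Phi X\otimes V$ for finite-dimensional $G$-modules $V$.
\end{lemma}
\begin{proof}
For $Z\in\CY(P)$, formula \eqref{eq:YD} shows that $z\mapsto fz$ is a homomorphism of $B$-modules from $\kk_{\varpi-\alpha}\otimes Z\otimes\kk_{-\varpi}\cong Z\otimes\kk_{-\alpha}$ to $Z$. Its cone computes $L\pi^*Z$. So we have a triangle
\[
DX\otimes\kk_{-\alpha}\to DX\to L\pi^*R\pi_*X,
\]
and the composite of the second map with the counit is the evaluation $DX\to X$. The octahedral axiom gives \eqref{eq:tri2}.

Let $\CY'$ be the category of $B$-modules with an action of $\CO(P)$ satisfying \eqref{eq:YD}. It contains $\CY(B)$, and has the free objects $F'(N)=\CO(P)\otimes N$. The restriction $\CY(P)\to\CY'$ has the right adjoint $\Ind_B^P$. As before, its derived functor is computed on underlying $B$-modules, so it extends $R\pi_*$. Right multiplication by $f$ gives an exact sequence
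\[
0\to F'(N\otimes\kk_{-\alpha})\to F'(N)\to F_B(N)\to0.
\]
The natural morphism $F_P(R\Ind_B^PN)\to R\Ind_B^PF'(N)$ is an isomorphism. To see this, filter $\CO(P)$ by sub-bimodules with simple quotients. The $B$-module $F'(N)$ then has quotients $E\otimes N\otimes E'$ with $P$-modules $E$, $E'$, and the tensor identity applies. Applying $L\pi^*R\Ind_B^P$ to the exact sequence we obtain a triangle
\[
F_B(D(N\otimes\kk_{-\alpha}))\to F_B(DN)\to L\pi^*R\pi_*F_B(N).
\]
The composite with the counit is again induced by the evaluation, and \eqref{eq:tri1} follows.

Finally, $\CO(P)$ acts on $V$ through $\CO(B)$, so $\pi^*$ commutes with $(\bullet)\otimes V$. The same then holds for its derived functor and, since $V$ has duals, for the right adjoint and the counit.
\end{proof}

\subsection{}
Let $\xi\in\Lambda_\BR$ satisfy $a<(\xi,\alpha^\vee)<a+1$ with $a\in\BZ$. We attach to $i$ and $\xi$ the functor
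\[
\sigma X=\Phi(X\otimes\kk_{-a\varpi})\otimes\kk_{as\varpi}.
\]
It commutes with tensoring by finite-dimensional $G$-modules.

\begin{lemma}\label{lem:sigma}
\begin{itemize}
\item[(i)] $\sigma M(\mu)$ is built from one copy of $M(s\mu)$ and shifts of objects $M(\nu)$ with $|\nu-s\xi|<|\mu-\xi|$.
\item[(ii)] $h_{s\mu}(\sigma X)$ is built from one copy of $h_\mu(X)$ and shifts of complexes $h_\nu(X)$ with $|\nu-\xi|<|\mu-\xi|$.
\item[(iii)] If $a=0$ or $a=-1$, then $\sigma M(0)\cong M(0)$.
\item[(iv)] If $a=-1$ and $(\mu,\alpha^\vee)>0$, then $h_{s\mu}(\sigma X)$ is built from complexes $h_\nu(X)$ and $h_\nu(X)[1]$ with $\nu\in[\mu,s\mu]$.
\end{itemize}
\end{lemma}
\begin{proof}
Set $n=(\mu,\alpha^\vee)$. We use the table in \ref{ss:rank1}. By \eqref{eq:tri1}, apart from shifts of $M(\nu)$ with $\nu\in\,]\mu,s\mu[$, the object $\Phi M(\mu)$ is built from
\[
M(s\mu)\quad(n\geqq0),\qquad\qquad M(s\mu),\ M(\mu),\ M(\mu)[-1]\quad(n<0).
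\]
By \eqref{eq:tri2} and \eqref{eq:adj}, $h_{s\mu}(\Phi X)$ is built from $R\Hom_B(C^\vee\kk_{s\mu},X)$ and $R\Hom_B(D^\vee\kk_{s\mu+\alpha},X)[1]$. So, apart from shifts of $h_\nu(X)$ with $\nu\in\,]\mu,s\mu[$, it is built from
\[
h_\mu(X)\quad(n\geqq0),\qquad\qquad h_\mu(X),\ h_{s\mu}(X),\ h_{s\mu}(X)[-1]\quad(n<0).
\]
For $n>0$ the omitted terms are shifted by $0$ or $1$.

If $a=0$, the points of $]\mu,s\mu[$ are closer to $\xi$ than $\mu$ is, and so is $s\mu$ when $n<0$. This proves (i) and (ii) for $a=0$, and the general case follows by translation. Taking $\mu=0$ and $\mu=\varpi$ in the first list gives (iii). Applying the second list to $\mu+\varpi$ and $X\otimes\kk_\varpi$ gives (iv).
\end{proof}

\section{Alcoves}
\subsection{}
Let $\CK$ be the thick subcategory of $D^b(\CY(B))$ generated by all the $M(\nu)$. It is stable under the functors $\sigma$, and under tensoring with $\kk_\lambda$ and with finite-dimensional $G$-modules. For a finite set $\Omega\subset\Lambda$ let $\CK_\Omega$ be the thick subcategory generated by the $M(\nu)$ with $\nu\in\Omega$. Let $\CK_\Omega^\perp\subset\CK$ be the common kernel of the $h_\nu$ with $\nu\in\Omega$.

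\begin{lemma}\label{lem:proj}
Every $X\in\CK$ has a functorial morphism $X\to\pp_\Omega X$ with $\pp_\Omega X\in\CK_\Omega^\perp$ and with cone in $\CK_\Omega$. The complex $h_\mu(\pp_\Omega X)$ depends on $\Omega$ only through $\{\nu\in\Omega\mid\nu\leqq\mu\}$.
\end{lemma}
\begin{proof}
Let $\pp_\nu X$ be the cone of $M(\nu)\otimes^L_{\CO(H)}h_\nu(X)\to X$. By \eqref{eq:exc} we have $h_\nu(\pp_\nu X)=0$, and $h_\mu(\pp_\nu X)=h_\mu(X)$ unless $\nu\leqq\mu$. Apply the $\pp_\nu$ for $\nu\in\Omega$ successively, in an order refining $\leqq$. This gives $\pp_\Omega X$, which is unique by orthogonality. For the last assertion let the $\nu\leqq\mu$ come first.
\end{proof}

For $\xi\in\Lambda_\BR$ and $\mu\in\Lambda$ we set
\[
\Omega(\mu,\xi)=\{\nu\in\Lambda\mid|\nu-\xi|<|\mu-\xi|\},\qquad
m_\mu^\xi(X)=h_\mu(\pp_{\Omega(\mu,\xi)}X).
\]
The walls are the hyperplanes $(\,\cdot\,,\beta^\vee)=r$ with $\beta\in\Delta^+$ and $r\in\BZ$. The positive side of such a wall is given by $(\,\cdot\,,\beta^\vee)>r$. The alcoves are the components of the complement of the walls.

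\begin{lemma}\label{lem:m}
Let $\xi$ lie in an alcove, and let $X\in\CK$.
\begin{itemize}
\item[(i)] $m_{\mu+\lambda}^{\xi+\lambda}(X\otimes\kk_\lambda)\cong m_\mu^\xi(X)$ for $\lambda\in\Lambda$.
\item[(ii)] $m_{s\mu}^{s\xi}(\sigma X)\cong m_\mu^\xi(X)$, where $\sigma$ is attached to $i$ and $\xi$.
\item[(iii)] If $\xi-\mu$ is dominant, then $m_\mu^\xi(X)=h_\mu(X)$.
\item[(iv)] Up to isomorphism, $m_\mu^\xi(X)$ depends on $\xi$ only through its alcove.
\end{itemize}
\end{lemma}
\begin{proof}
(i) is clear. For (ii) set $\Omega=\Omega(\mu,\xi)$. By Lemma \ref{lem:sigma}, $\sigma$ maps $\CK_\Omega$ to $\CK_{s\Omega}$ and $\CK_\Omega^\perp$ to $\CK_{s\Omega}^\perp$, and $h_{s\mu}(\sigma X')\cong h_\mu(X')$ for $X'\in\CK_\Omega^\perp$. In (iii) no element of $\Omega$ is $\leqq\mu$, so Lemma \ref{lem:proj} applies. For (iv), the Weyl chamber of $\xi-\mu$ and the integers $a$ depend only on the alcove. Hence one and the same sequence of functors $\sigma$ reduces us to (iii).
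\end{proof}

\subsection{}
For $\xi$ in an alcove we set
\[
\CA_\xi=\{X\in\CK\mid m_\mu^\xi(X)\leqq0\text{ for all }\mu\in\Lambda\}.
\]
This class is closed under extensions, direct summands and the shift $[1]$. By Lemma \ref{lem:m}, $X\in\CA_\xi$ is equivalent to $\sigma X\in\CA_{s\xi}$, and to $X\otimes\kk_\lambda\in\CA_{\xi+\lambda}$.

\begin{proposition}\label{prop:mono}
If $\xi^+$ is on the positive side of every wall separating it from $\xi^-$, then $\CA_{\xi^+}\subset\CA_{\xi^-}$.
\end{proposition}
\begin{proof}
Using a minimal gallery we may assume that only one wall $(\,\cdot\,,\beta^\vee)=r$ separates the two points. If $\beta$ is not simple, choose $i$ such that $s_i\beta$ is a positive root of smaller height. The same functor $\sigma$ is attached to $\xi^+$ and $\xi^-$, so we may pass to $s_i\xi^\pm$. By induction and a translation we may thus assume that the wall is $(\,\cdot\,,\alpha^\vee)=0$ with $\alpha$ simple.

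Choose $\xi$ on the common face of the two alcoves, so general that any two distinct weights equidistant from $\xi$ are exchanged by $s$. Let $X\in\CA_{\xi^+}$, and fix $\mu$ with $(\mu,\alpha^\vee)\geqq0$. By Lemma \ref{lem:m}(iv) we may take $\xi^\pm=\xi\pm\epsilon\alpha$ with $\epsilon>0$ small. Set $\Omega=\Omega(\mu,\xi)$ and $X'=\pp_\Omega X$. Then $\Omega=s\Omega=\Omega(\mu,\xi^+)=\Omega(s\mu,\xi^-)$.

If $s\mu=\mu$, we get $m_\mu^{\xi^-}(X)=m_\mu^{\xi^+}(X)\leqq0$. Otherwise $\Omega(s\mu,\xi^+)=\Omega\cup\{\mu\}$ and $s\mu<\mu$, so Lemma \ref{lem:proj} gives
\[
h_\mu(X')=m_\mu^{\xi^+}(X)\leqq0,\qquad
m_{s\mu}^{\xi^-}(X)=h_{s\mu}(X')=m_{s\mu}^{\xi^+}(X)\leqq0.
\]
Let $\sigma$ be attached to $\xi^-$. Since $\sigma X'\in\CK_\Omega^\perp$, we obtain in the same way
\[
m_\mu^{\xi^-}(X)=m_\mu^{\xi^-}(X')\cong m_{s\mu}^{\xi^+}(\sigma X')=h_{s\mu}(\sigma X').
\]
This is $\leqq0$ by Lemma \ref{lem:sigma}(iv), because $]\mu,s\mu[\,\subset\Omega$.
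\end{proof}

\begin{proposition}\label{prop:tensor}
If $X\in\CA_\xi$ and $V$ is good, then $X\otimes V\in\CA_\xi$.
\end{proposition}
\begin{proof}
First let $X=M(0)$ and $\xi=-\epsilon\rho$ with $\epsilon>0$ small. Given $\mu$, choose $w\in W$ with $w(\xi-\mu)$ dominant. Then $-w\mu\in\Lambda^+$. By Lemma \ref{lem:m} and Lemma \ref{lem:sigma}(iii),
\[
m_\mu^\xi(M(0)\otimes V)\cong h_{w\mu}(M(0)\otimes V),
\]
and this is $\leqq0$ by Proposition \ref{prop:B}. Now Proposition \ref{prop:mono} and a translation give
\begin{equation}\label{eq:dom}
M(\mu)\otimes V\in\CA_\xi\quad\text{whenever $\mu-\xi$ is dominant.}
\end{equation}

In general we may move $\xi$ within its alcove so that the distances $|\mu-\xi|$ are pairwise distinct. Enumerate $\Lambda=\{\mu_1,\mu_2,\dots\}$ by increasing distance, and set $\Omega_r=\{\mu_1,\dots,\mu_r\}$. Then $X$ is built from the finitely many non-zero fibers $X_r$ of $\pp_{\Omega_{r-1}}X\to\pp_{\Omega_r}X$. We have $X_r\in\CK_{\Omega_r}\cap\CK_{\Omega_{r-1}}^\perp$ and $h_{\mu_r}(X_r)=m_{\mu_r}^\xi(X)\leqq0$. So we may assume, with $\Omega=\Omega(\mu,\xi)$, that
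\[
X\in\CK_{\Omega\cup\{\mu\}}\cap\CK_\Omega^\perp,\qquad h_\mu(X)\leqq0.
\]
By Lemma \ref{lem:sigma} the triple $(\sigma X,s\mu,s\xi)$ is of the same kind. Hence we may also assume that $\mu-\xi$ is dominant. Then no element of $\Omega$ is $\geqq\mu$, so $M(\mu)\in\CK_\Omega^\perp$. It follows that $\pp_\mu X$ lies in $\CK_{\Omega\cup\{\mu\}}$ and in its orthogonal, and is zero. Thus $X\cong M(\mu)\otimes^L_{\CO(H)}h_\mu(X)$, where $h_\mu(X)$ is represented by a bounded complex of finitely generated projective modules in degrees $\leqq0$. We conclude by \eqref{eq:dom}.
\end{proof}

\section{Tilting objects}
\subsection{}
Fix $J$ and $t$ as in Theorem \ref{thm:main}, and write $P=P_J$, $L=L_J$. The element $t$ acts on $L$-modules by automorphisms. Let $\CC\subset\CY(P)$ be the full subcategory of those $X$ for which
\begin{equation}\label{eq:C}
b_{E,X}=c_{E,X}\circ(t\otimes1)\quad\text{for all $L$-modules $E$.}
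\end{equation}
It is closed under subquotients, direct sums and tensoring with $G$-modules. For $q=1$ it is the category of $P$-equivariant quasi-coherent sheaves on $tN_J$.

The right side of \eqref{eq:C} defines an action of $\CO(L)$ on every $P$-module $E'$. We set
\[
F(E')=\CO(P)\otimes_{\CO(L)}E'=\CN^J\otimes E'.
\]
This is the quotient of $F_P(E')$ obtained by imposing \eqref{eq:C} on the generators. Both sides of \eqref{eq:C} satisfy \eqref{eq:YB}. Hence, if they agree on a $P$-submodule of an object of $\CY(P)$, they agree on the $\CO(P)$-submodule which it generates. So $F(E')\in\CC$, and $F$ is an exact left adjoint of the forgetful functor on $\CC$. As before, $F(E')\otimes V\cong F(E'\otimes V)$ for finite-dimensional $G$-modules $V$. For $J=\emptyset$ we have $F(\kk)=\CO(B)_{\ad,t}$.

The action of $\CO(L)$ given by \eqref{eq:C} factors through $\CO(B_J)$. By \eqref{eq:free}, $\CO(P)$ therefore acts on objects of $\CC$ through $\CO(B)$. This gives an exact restriction functor $\CC\to\CY(B)$, which we omit from the notation. It sends $F(E')$ to $\CO(B)\otimes_{\CO(B_J)}E'$.

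Set $\Lambda_J=\{\mu\in\Lambda\mid(\mu,\alpha_j^\vee)\leqq0\ (j\in J)\}$. For $\mu\in\Lambda_J$ let $E(\mu)$ and $E^\nabla(\mu)$ be the Weyl module and the dual Weyl module of $L$ with lowest weight $\mu$, and set $N(\mu)=F(E(\mu))$. Kempf's theorem for $L$ gives
\[
R\Hom_\CC(N(\mu),X)=R\Hom_P(E(\mu),X)=h_\mu(X).
\]
The $N(\mu)$ satisfy \eqref{eq:exc} with $\kk$ in place of $\CO(H)$. Let $\CK^J\subset D^b(\CC)$ be the thick subcategory which they generate. It contains $F(E)$ for every finite-dimensional $P$-module $E$. For finite $\Omega\subset\Lambda$ let $\CK^J_\Omega$ be generated by the $N(\nu)$ with $\nu\in\Omega\cap\Lambda_J$. Lemma \ref{lem:proj} holds in $\CK^J$ with the same proof, and gives functors $\pp^J_\Omega$.

\subsection{}
Let $\eta\in\Lambda_\BR$ satisfy $(\eta,\alpha_j^\vee)=1$ for $j\in J$. The action $w*\mu=w(\mu-\rho_J)+\rho_J$ of $W_J$ fixes $\eta$.

\begin{lemma}\label{lem:ball}
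Let $\Omega$ be the set of weights in an open ball with center $\eta$. The restriction functor maps $\CK^J_\Omega$ to $\CK_\Omega$, and it takes $\pp^J_\Omega X$ to $\pp_\Omega X$ for $X\in\CK^J$.
\end{lemma}
\begin{proof}
For $X\in D^b(\CY(B))$ consider the $\Lambda$-graded complex $\tau(X)=\CO(H)\otimes^L_{\CO(B)}X$. Assume that the weights of $H^*(X)$ lie in finitely many cones $\kappa+Q^+$, and that $H^*(\tau(X))$ is finite-dimensional with weights in $\Omega$. We claim that $X\in\CK_\Omega$. If $X\ne0$, let $\nu$ be a minimal weight of $H^*(X)$. Then $h_\nu(X)=X_\nu=\tau(X)_\nu$. So $\nu\in\Omega$, and passing to $\pp_\nu X$ removes the weight $\nu$ from $\tau(X)$ and changes no other weight. The claim follows by induction.

For $\mu\in\Omega\cap\Lambda_J$ we have $\tau(N(\mu))=\kk\otimes^L_{\CN_J}E(\mu)$. By \eqref{eq:Tor} its cohomology is finite-dimensional, with weights $\kappa+\gamma$, where $\kappa$ is a weight of $E(\mu)$ and $\gamma$ is a sum of distinct elements of $\Delta_J^+$. Here $\kappa$ lies in the convex hull of $W_J\mu$, and $\gamma-\rho_J$ in that of $W_J(-\rho_J)$. Both $\mu$ and $-\rho_J$ are antidominant for $L$, so $\kappa+\gamma$ lies in the convex hull of $W_J*\mu$. Hence $\kappa+\gamma\in\Omega$, and $N(\mu)\in\CK_\Omega$.

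It remains to show that $X'=\pp^J_\Omega X$ satisfies $h_\nu(X')=0$ for all $\nu\in\Omega$. This is true for $\nu\in\Lambda_J$. If $(\nu,\alpha_j^\vee)>0$ with $j\in J$, then $D_jX'=X'$ gives
\begin{equation}\label{eq:Bott}
h_\nu(X')=R\Hom_B(D_j^\vee\kk_\nu,X').
\end{equation}
The weights of $D_j^\vee\kk_\nu$ are $<\nu$ and lie on the segment from $\nu$ to $s_j*\nu$, hence in $\Omega$. We conclude by induction on $\nu$.
\end{proof}

In particular, restriction maps $\CK^J$ to $\CK$. From now on we assume that $\eta$ is \emph{general}: any two weights equidistant from $\eta$ differ by an element of $\BR\Delta_J$. This excludes countably many hyperplanes, and is preserved under translation by weights orthogonal to $\Delta_J$. A general $\eta$ lies on no wall with $\beta\notin\Delta_J$.

Suppose that $(\mu,\alpha_j^\vee)\leqq1$ for all $j\in J$. Then
\begin{equation}\label{eq:tie}
\nu<\mu,\ \ \mu-\nu\in\BR\Delta_J\quad\Longrightarrow\quad|\nu-\eta|>|\mu-\eta|.
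\end{equation}
So no $\nu<\mu$ is at the same distance from $\eta$ as $\mu$. By Lemma \ref{lem:proj} we get $m_\mu^\xi=m_\mu^\eta$ for all $\xi$ close enough to $\eta$. We set
\[
\CA^J_\eta=\{X\in\CK^J\mid m_\mu^\eta(X)\leqq0\text{ for all }\mu\in\Lambda_J\},\qquad
\varpi^J=\sum_{i\notin J}\varpi_i.
\]

\begin{proposition}\label{prop:par}
If $X\in\CA^J_\eta$ and $V$ is good, then $X\otimes V\in\CA^J_\eta$. Moreover, $\CA^J_{\eta+\varpi^J}\subset\CA^J_\eta$.
\end{proposition}
\begin{proof}
Set $\xi=\eta-\epsilon\rho_J$ with $\epsilon>0$ small. By Propositions \ref{prop:mono} and \ref{prop:tensor} it suffices to show that $X\in\CK^J$ lies in $\CA^J_\eta$ if and only if its restriction lies in $\CA_\xi$.

For $j\in J$ we have $D_j(X\otimes\kk_{-\varpi_j})=0$. Hence the functor $\sigma$ for $j$ and $a=1$ sends $X$ to $X\otimes\kk_{-\alpha_j}[-1]$. By Lemma \ref{lem:m}, for $\xi'$ in an alcove with $0<(\xi',\alpha_j^\vee)<1$, we get
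\[
m_\mu^{\xi'}(X)\cong m_{s_j*\mu}^{s_j*\xi'}(X)[1].
\]
Given $\mu\in\Lambda$, choose $w\in W_J$ such that $\mu'=w*\mu$ satisfies $(\mu',\alpha_j^\vee)\leqq1$ for all $j\in J$. The formula applies at each step of a reduced expression of $w$. Since $\epsilon$ may be decreased freely, we obtain
\[
m_\mu^\xi(X)\cong m_{\mu'}^\eta(X)[\ell(w)].
\]
If $(\mu',\alpha_j^\vee)=1$ for some $j\in J$, the right side is zero by Lemma \ref{lem:ball} and \eqref{eq:Bott}. Otherwise $\mu'\in\Lambda_J$. For $\mu\in\Lambda_J$ we can take $w=1$. This proves the equivalence.
\end{proof}

\subsection{}\label{ss:deg}
Enumerate $\Lambda_J=\{\mu_1,\mu_2,\dots\}$ by weakly increasing distance from $\eta$, and set $\Omega_r=\{\mu_1,\dots,\mu_r\}$. By Lemma \ref{lem:ball}, Lemma \ref{lem:proj} and \eqref{eq:tie} we have
\begin{equation}\label{eq:mr}
m_{\mu_r}^\eta=h_{\mu_r}\circ\pp^J_{\Omega_{r-1}}\quad\text{on }\CK^J,
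\end{equation}
however the ties are broken. This functor kills $\CK^J_{\Omega_{r-1}}$. It sends $N(\mu_r)$ to $\kk$, by Lemma \ref{lem:proj} and because $h_\nu(N(\mu_r))=0$ for $\nu<\mu_r$.

Define the \emph{degree} of a weight by $\deg\nu=(\nu,\varpi^J)$. The degrees form a discrete set. Let $E$ be an $L$-module whose weights have degree $d$. Then $F(E)$ has degrees $\geqq d$, and its part of degree $d$ is $E$. If $X$ has degrees $\geqq d$, its part $X_d$ of degree $d$ is a $P$-submodule, and
\[
R\Hom_\CC(F(E),X)=R\Hom_L(E,X_d).
\]
It follows that every $X\in\CK^J$ has a canonical finite filtration by degree, starting from the lowest. Its graded pieces are $F(\tau_dX)$, where $\tau_dX$ is a bounded complex of finite-dimensional $L$-modules with weights of degree $d$. We write $X_{<d}\to X\to X_{\geqq d}$ for the resulting triangles, and define $X_{>d}$ similarly.

\begin{lemma}\label{lem:bundle}
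Assume that $X\in\CA^J_\eta$, and that $\Ext^j(X,Z)=0$ for all $Z\in\CA^J_\eta$ and $j>0$. Then each $\tau_dX$ is a tilting $L$-module placed in cohomological degree $0$. In particular $X\in\CC$.
\end{lemma}
\begin{proof}
By the highest weight structure on $L$-modules it suffices to show, for $\mu\in\Lambda_J$ of degree $d$, that
\[
R\Hom_L(E(\mu),\tau_dX)\leqq0,\qquad R\Hom_L(\tau_dX,E^\nabla(\mu))\leqq0.
\]
Note that $|\nu-\eta-r\varpi^J|^2-|\nu-\eta|^2+2r\deg\nu$ is independent of $\nu$.

Let $\eta'=\eta-r\varpi^J$ with $r\gg0$, and $\Omega=\Omega(\mu,\eta')$. Then $X_{<d}\in\CK^J_\Omega$. By \eqref{eq:tie} every $\nu\in\Omega$ with $\nu\leqq\mu$ has degree $<d$, so that $h_\nu(X_{\geqq d})=0$. Hence
\[
m_\mu^{\eta'}(X)=h_\mu(X_{\geqq d})=R\Hom_L(E(\mu),\tau_dX).
\]
This is $\leqq0$, because $X\in\CA^J_{\eta'}$ by Proposition \ref{prop:par}.

Next let $\eta'=\eta+r\varpi^J$ with $r\gg0$, and $\Omega=\Omega(\mu,\eta')$. Now all elements of $\Omega$ have degree $\geqq d$, and $X_{>d}\in\CK^J_\Omega$. Set $Z=\pp^J_\Omega N(\mu)$. Using \eqref{eq:mr} for $\eta'$, with $\mu$ first among its ties, we find $m_\mu^{\eta'}(Z)=\kk$ and $m_\nu^{\eta'}(Z)=0$ for the other $\nu\in\Lambda_J$. So $Z\in\CA^J_{\eta'}\subset\CA^J_\eta$, and $R\Hom(X,Z)\leqq0$. Since $Z$ has degrees $\geqq d$ and is right orthogonal to $X_{>d}$, we have
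\[
R\Hom(X,Z)=R\Hom_L(\tau_dX,Z_d).
\]
Here $Z_d$ is the projection of $E(\mu)$ to the right orthogonal of the $E(\nu)$ with $\nu\in\Omega\cap\Lambda_J$ of degree $d$. By \eqref{eq:tie} these $\nu$ include all elements of $\Lambda_J$ of degree $d$ which are $>\mu$. Hence these $E(\nu)$ generate the cone of $E(\mu)\to E^\nabla(\mu)$. As $E^\nabla(\mu)$ is right orthogonal to them, $Z_d\cong E^\nabla(\mu)$.
\end{proof}

\subsection{}
\begin{theorem}\label{thm:tilt}
There are objects $T_1,T_2,\dots$ of $\CC$ with the following properties.
\begin{itemize}
\item[(i)] $T_1=F(\kk)$, and each $T_r$ has a finite filtration with quotients $F(E)$, where the $E$ are finite-dimensional tilting $L$-modules.
\item[(ii)] The $T_r$ generate $\CK^J$.
\item[(iii)] $\Ext^j_\CC(T_r,T_{r'}\otimes V)=0$ for all $r,r'$, all good $V$ and $j>0$.
\end{itemize}
\end{theorem}
\begin{proof}
For $\mu\in\Lambda_J$ we have $|\mu-\rho_J|^2\geqq|\mu|^2+|\rho_J|^2$. So we can choose a general $\eta$ near $\rho_J$ for which $\mu_1=0$.

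The category $\CK^J_{\Omega_{r-1}}$ is generated by a finite exceptional collection, and $R\Hom$ is finite-dimensional on $\CK^J$. Hence $N(\mu_r)$ has a projection $R_r$ to the left orthogonal of $\CK^J_{\Omega_{r-1}}$. By \eqref{eq:mr},
\[
R\Hom(R_r,\bullet)=m_{\mu_r}^\eta,\qquad m_{\mu_r}^\eta(R_r)=\kk,\qquad m_{\mu_l}^\eta(R_r)=0\quad(l>r).
\]
Also $\Ext^j(R_r,Z)=0$ for $Z\in\CA^J_\eta$ and $j>0$.

Start with $X=R_r$. For $l=r-1,\dots,1$ successively, replace $X$ by the cone of the evaluation
\[
\bigoplus_{j>0}\Ext^j(R_l,X)\otimes R_l[-j]\to X.
\]
This step achieves $m_{\mu_l}^\eta(X)\leqq0$, and does not change $m_{\mu_{l'}}^\eta(X)$ for $l'>l$. Let $T_r$ be the final object. It lies in $\CA^J_\eta$, and is built from $R_r$ and objects $R_l[-j]$ with $l<r$ and $j\geqq0$. Hence $\Ext^j(T_r,Z)=0$ for $Z\in\CA^J_\eta$ and $j>0$, and $T_1,\dots,T_r$ generate $\CK^J_{\Omega_r}$.

This gives (ii). Assertion (i) follows from Lemma \ref{lem:bundle} and $T_1=R_1=N(0)$. Assertion (iii) follows from Proposition \ref{prop:par}.
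\end{proof}

\section{Main result}
\subsection{}\label{ss:Dmod}
With its regular coaction, $\CO(G)$ is an algebra in the category of $G$-modules, hence in $\CY(P)$. We define $\Mod(\DD_{J,t})$ to be the category of right $\CO(G)$-module objects in $\CC$. Thus an object is a $P$-equivariant $\CO(G)$-module, that is, a quasi-coherent sheaf on the quantized $G/P$, together with a compatible action of $\CO(P)$ subject to \eqref{eq:C}. This action plays the role of the vector fields, and \eqref{eq:C} that of the twisting condition in \cite{BK}, \cite{BK2}.

It is a Grothendieck category. The forgetful functor to $\CC$ has the exact left adjoint $X\mapsto\widetilde X=X\otimes\CO(G)$. We set
\[
\DD_{J,t}(E)=F(E)\otimes\CO(G),\qquad\DD_{J,t}=\DD_{J,t}(\kk).
\]
Then
\begin{equation}\label{eq:RHom}
R\Hom(\DD_{J,t}(E),\CM)=R\Hom_P(E,\CM).
\end{equation}
For $E=\kk$ this is the cohomology of $\CM$. In particular the cohomology of $\DD_{J,t}$ is $R\Ind_P^GF(\kk)$.

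By the fundamental theorem on Hopf modules, $V\otimes\CO(G)$ is a direct sum of $\dim V$ copies of $\CO(G)$ for any $G$-module $V$. Hence
\begin{equation}\label{eq:Hopf}
\widetilde{X\otimes V}\cong\widetilde X^{\oplus\dim V}.
\end{equation}

\begin{lemma}\label{lem:cd}
For finite-dimensional $E$ and $\CM\in\Mod(\DD_{J,t})$ we have $\Ext^j(\DD_{J,t}(E),\CM)=0$ for $j>n_0$. The $\DD_{J,t}(E)$ are compact generators of $D(\Mod(\DD_{J,t}))$.
\end{lemma}
\begin{proof}
The group in question is $H^j(P,E^*\otimes\CM)$. By the tensor identity each $R^j\Ind_P^G(E^*\otimes\CM)$ is a Hopf module, hence an injective $G$-module. So the group equals $(R^j\Ind_P^G(E^*\otimes\CM))^G$, which vanishes for $j>n_0$. These functors of $\CM$ also commute with direct sums, and compactness follows.

For a complex $\CM$, every cocycle of degree $j$ lies in a finite-dimensional $P$-submodule $E$ of cocycles. So its class is in the image of the map on cohomology induced by a morphism $\DD_{J,t}(E)\to\CM[j]$. This proves generation.
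\end{proof}

\begin{lemma}\label{lem:gen}
There is an $r$ such that the thick subcategory generated by $\widetilde T_1,\dots,\widetilde T_r$ contains $\DD_{J,t}(E)$ for all finite-dimensional $E$.
\end{lemma}
\begin{proof}
Let $\mu=w\lambda$ with $\lambda\in\Lambda^+$ and $|\mu|>|\rho|$. Then $(\lambda,\alpha_i^\vee)\geqq2$ for some $i$. A weight $\kappa\ne\varpi_i$ of $\nabla(\varpi_i)$ satisfies $|\kappa|\leqq|\varpi_i|$ and $\varpi_i-\kappa\geqq\alpha_i$, whence $|\lambda-\varpi_i+\kappa|<|\lambda|$. So $\kk_{\mu-w\varpi_i}\otimes\nabla(\varpi_i)$ has the weight $\mu$ once, and all its other weights are shorter. The weight $\mu-w\varpi_i$ is also shorter.

By induction the bounded derived category of finite-dimensional $B$-modules is generated by the $\kk_\nu\otimes V$, where $|\nu|\leqq|\rho|$ and $V$ is a finite-dimensional $G$-module. Since $R\Ind_B^PE=E$, that of $P$-modules is generated by the $(R\Ind_B^P\kk_\nu)\otimes V$. Choose $r$ such that $T_1,\dots,T_r$ generate the finitely many objects $F(R\Ind_B^P\kk_\nu)$, and use \eqref{eq:Hopf}.
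\end{proof}

\subsection{}
We now prove Theorem \ref{thm:main}. Take $r$ as in Lemma \ref{lem:gen}, and set $T=T_1\oplus\dots\oplus T_r$ and $\CE=\widetilde T$. Assertion (i) follows from Theorem \ref{thm:tilt}(i).

We have $\Ext^j(\CE,\CE)=\Ext^j_\CC(T,T\otimes\CO(G))$. By Theorem \ref{thm:tilt}(i) the functor $\Ext^j_\CC(T,\bullet)$ commutes with direct limits. Since $\CO(G)$ is a union of good submodules, (ii) follows from Theorem \ref{thm:tilt}(iii).

By Lemmas \ref{lem:cd} and \ref{lem:gen}, $\CE$ is a compact generator. By (ii) and \cite{Ke}, $\Psi=R\Hom(\CE,\bullet)$ is an equivalence of the unbounded derived categories. It identifies the compact objects, which are the perfect complexes on both sides.

By Lemma \ref{lem:cd}, $\Psi$ maps $D^{[a,b]}$ to $D^{[a,b+n_0]}$. Conversely, let $\Psi\CM\in D^{[a,b]}$. Then $\CM\in D^{\leqq b}$, because $\Psi^{-1}$ sends $A$ to $\CE$ and commutes with direct sums. Since $\Psi\DD_{J,t}(E)\in D^{\leqq n_0}$, we have $\Hom(\DD_{J,t}(E),\CM[j])=0$ for $j<a-n_0$. As in the proof of Lemma \ref{lem:cd}, this gives $\CM\in D^{\geqq a-n_0}$. We have proved (iii).

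By these bounds, for (iv) it suffices to bound the projective dimension, measured by the vanishing of $\Ext$, of the objects of $\Mod(\DD_{J,t})$. By Eklof's lemma such a bound is inherited by transfinite extensions. So Lemma \ref{lem:cd} gives the bound $n_0$ for $\DD_{J,t}(E)$, with $E$ of any dimension.

Let $X\in\CC$ have degrees bounded below, in the sense of \ref{ss:deg}. Resolve it using the surjections $F(X')\to X'$. The connected graded algebra $\CN^J$ has global dimension at most $n_0$, by \eqref{eq:Tor} and since $\CN_I$ is free over it. So the $n_0$-th kernel is free over $\CN^J$. Filtering it by the degree of the generators, we get quotients of the form $F(E)$. Hence $\widetilde X$ has projective dimension at most $2n_0$. Any object of $\CC$ is a transfinite extension of such $X$, so the same bound holds for all $X\in\CC$.

Finally let $\CM\in\Mod(\DD_{J,t})$. The formula $(m\otimes a)\cdot g=mg_1\otimes S(g_2)a$ defines a right action of $\CO(G)$ on $\widetilde\CM$. It is an action by endomorphisms in $\Mod(\DD_{J,t})$, because $g_1\otimes S(g_2)$ is invariant. This action is free, and $\widetilde\CM\otimes_{\CO(G)}\kk\cong\CM$. A projective resolution of $\kk$ therefore gives a resolution of $\CM$ by summands of direct sums of copies of $\widetilde\CM$. Its length is at most the global dimension of $\CO(G)$. This completes the proof of Theorem \ref{thm:main}. \qed

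\begin{remark}\label{rem:need}
Let $Y$ be the object $F(\kk)$ for $J=\{i\}$. Then $X=Y\otimes\kk_{-\varpi_i}$ satisfies \eqref{eq:C} for $J=\emptyset$ and a certain $t$. Since $D_iX=0$, the non-zero $D$-module $\widetilde X$ has no cohomology. So for every $q$ there are $t$ for which $\DD_{\emptyset,t}$ alone is not a generator.
\end{remark}

\section{Global sections on the flag manifold}\label{sec:Borel}
\subsection{}
We prove Theorem \ref{thm:Borel}. For $\mu\in\Lambda^+$ set, as in \cite[Section 8.2]{T3},
\begin{align*}
N_R&=\Hom_G(\Delta_R(\mu),\CO_R(G)_\ad)\otimes_{\CO_R(H)^{W\bullet}}\CO_R(H),\\
M^j_R&=\Ext^j_B(\Delta_R(\mu),\CO_R(B)_\ad).
\end{align*}
By \cite[Lemma 8.3, Proposition 8.5]{T3}, $N_R$ commutes with base change, and it suffices to show that $M_R^j=0$ for $j>0$ and that $N_R\to M_R^0$ is bijective.

Apply $\Hom_B(\Delta_\BA(\mu),\bullet)$ to the standard resolution of $\CO_\BA(B)_\ad$. We obtain a complex $K$ of finitely generated projective $\CO_\BA(H)$-modules with $M_R^j=H^j(R\otimes_\BA K)$ (see \cite[Sections 4.4 and 5.3]{T3}). It is bounded, since the weights of the $j$-th term of the resolution have height at least $j$.

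By Proposition \ref{prop:B}, $\kk\otimes_\BA K\leqq0$ for all $\kk$ and $q$. Nakayama's lemma gives $H^j(K)=0$ for $j>0$. Hence $M_R^j=0$ for $j>0$, and $M^0_\BA$ is projective and commutes with base change. Its rank is the Euler characteristic of $K$, which is the rank of $\Delta_\BA(\mu)_0$. It remains to prove $N_\BA\cong M^0_\BA$.

\subsection{}
From now on we work over $\BA$. Set $E=\Delta(\mu)$, $Z=\CO(H)^{W\bullet}$ and $\Gamma=\Hom_G(E,\CO(G)_\ad)$. We construct a basis of $\Gamma$ over $Z$, in the manner of \cite{JL}.

Filter $\CO(G)$ by the dominance order, with quotients $\nabla(\lambda)\otimes\Delta(\lambda)^*$ (see \cite[29.3]{L}, \cite[Proposition 3.3]{T3}). These are good under the adjoint action \cite[Proposition 3.4]{T3}. So the induced filtration of $\Gamma$ has quotients
\[
\Gamma_{\leqq\lambda}/\Gamma_{<\lambda}\cong\Hom_G(E\otimes\Delta(\lambda),\nabla(\lambda))\cong\Hom_B(E\otimes\Delta(\lambda),\BA_\lambda).
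\]
For $a\in\Gamma_{\leqq\lambda}$ the restriction $a|_H\in E_0^*\otimes\CO(H)$ involves only characters $\chi_\nu$ with $\nu$ in the convex hull of $W\lambda$. Up to a unit, the coefficient of $\chi_\lambda$ is obtained by evaluating the corresponding homomorphism on $E\otimes v_\lambda$. By the presentation of $\Delta(\lambda)$, this coefficient identifies $\Gamma_{\leqq\lambda}/\Gamma_{<\lambda}$ with
\begin{equation}\label{eq:PRV}
\{\psi\in E_0^*\mid\psi(f_i^{(n)}E)=0\text{ for }i\in I,\ n>(\lambda,\alpha_i^\vee)\}.
\end{equation}
Symmetrically, the coefficient of $\chi_{w_0\lambda}$ identifies it with the analogous submodule defined by the $e_i^{(n)}$ and $-w_0\lambda$. That submodule is all of $E_0^*$ when $\lambda$ is large.

For a canonical basis element $b$ of $E_0$ let $b^*$ be the dual basis element, and set $\lambda_b=\sum_i\varepsilon_i(b)\varpi_i$, where $\varepsilon_i$ is the usual function on the crystal. By \cite[14.3.2]{L} the module \eqref{eq:PRV} is spanned by the $b^*$ with $\lambda-\lambda_b\in\Lambda^+$. Choose $a_b\in\Gamma_{\leqq\lambda_b}$ with top coefficient $b^*$.

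The algebra $Z$ has a basis of quantum traces $c(\nu)$, $\nu\in\Lambda^+$, in which the coefficients of $\chi_\nu$ and $\chi_{w_0\nu}$ are units \cite[Lemma 6.6]{T3}. Hence the products $a_bc(\lambda-\lambda_b)$ with $\lambda-\lambda_b\in\Lambda^+$ give a basis of $\Gamma_{\leqq\lambda}/\Gamma_{<\lambda}$. So the $a_b$ form a $Z$-basis of $\Gamma$. Taking $\lambda$ large, we also see that the coefficients of $\chi_{w_0\lambda_b}$ in the $a_b|_H$ form a basis of $E_0^*$.

\subsection{}
Restriction to $H$ gives homomorphisms
\[
N_\BA=\bigoplus_b a_b\,\CO(H)\to M_\BA^0\to E_0^*\otimes\CO(H)
\]
between projective $\CO(H)$-modules of the same rank. As $\CO(H)$ is factorial, their top exterior powers are free. Let $d\in\CO(H)$ be the determinant of the first map. It divides $\det(a_b|_H)$.

Grade $\CO(H)$ by giving $\chi_\nu$ the degree $(\nu,\rho)$. By the previous subsection the highest and the lowest homogeneous components of $\det(a_b|_H)$ are units. The same then holds for its factor $d$. These two components of $d$ have the form $\pm q^r\chi_\nu$, so they remain non-zero at $q=1$.

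For $R=\BC$ and $q=1$ the map $N_R\to M_R^0$ is bijective by \cite[Proposition 8.7]{T3}. So $d$ specializes to a unit of $\BC[\Lambda]$, which is homogeneous. Therefore $d$ is itself homogeneous, and is a unit. This proves Theorem \ref{thm:Borel}. \qed

\begin{thebibliography}{99}
\bibitem{ACR} P.~Achar, N.~Cooney, S.~Riche, The parabolic exotic t-structure. \'Epijournal G\'eom. Alg\'ebrique 2 (2018), Art.~8.
\bibitem{AR} P.~Achar, S.~Riche, Reductive groups, the loop Grassmannian, and the Springer resolution. Invent. Math. 214 (2018).
\bibitem{APW} H.~H.~Andersen, P.~Polo, K.~Wen, Representations of quantum algebras. Invent. Math. 104 (1991).
\bibitem{BK} E.~Backelin, K.~Kremnizer, Localization for quantum groups at a root of unity. J. Amer. Math. Soc. 21 (2008).
\bibitem{BK2} E.~Backelin, K.~Kremnizer, Singular localization for quantum groups at generic $q$. Adv. Math. 249 (2013).
\bibitem{Be} R.~Bezrukavnikov, Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves. Invent. Math. 166 (2006).
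\bibitem{BM} R.~Bezrukavnikov, I.~Mirkovi\'c, Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution. Ann. of Math. 178 (2013).
\bibitem{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c, D.~Rumynin, Localization of modules for a semisimple Lie algebra in prime characteristic. Ann. of Math. 167 (2008).
\bibitem{BR} R.~Bezrukavnikov, S.~Riche, Affine braid group actions on derived categories of Springer resolutions. Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem{BG} K.~A.~Brown, K.~R.~Goodearl, Homological aspects of Noetherian PI Hopf algebras and irreducible modules of maximal dimension. J. Algebra 198 (1997).
\bibitem{CPS} E.~Cline, B.~Parshall, L.~Scott, Finite-dimensional algebras and highest weight categories. J. Reine Angew. Math. 391 (1988).
\bibitem{DP} C.~De Concini, C.~Procesi, Quantum groups. Lecture Notes in Math. 1565, Springer, 1993.
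\bibitem{Ga} D.~Gaitsgory, A conjectural extension of the Kazhdan--Lusztig equivalence. Publ. Res. Inst. Math. Sci. 57 (2021).
\bibitem{GZ} K.~R.~Goodearl, J.~J.~Zhang, Homological properties of quantized coordinate rings of semisimple groups. Proc. London Math. Soc. 94 (2007).
\bibitem{Jo} A.~Joseph, A decomposition theorem for Demazure crystals. J. Algebra 265 (2003).
\bibitem{JL} A.~Joseph, G.~Letzter, Separation of variables for quantized enveloping algebras. Amer. J. Math. 116 (1994).
\bibitem{Kal} D.~Kaledin, Derived equivalences by quantization. Geom. Funct. Anal. 17 (2008).
\bibitem{vdK} W.~van der Kallen, Longest weight vectors and excellent filtrations. Math. Z. 201 (1989).
\bibitem{Kas} M.~Kashiwara, The crystal base and Littelmann's refined Demazure character formula. Duke Math. J. 71 (1993).
\bibitem{Ke} B.~Keller, Deriving DG categories. Ann. Sci. \'Ec. Norm. Sup\'er. 27 (1994).
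\bibitem{LLM} V.~Lakshmibai, P.~Littelmann, P.~Magyar, Standard monomial theory for Bott--Samelson varieties. Compositio Math. 130 (2002).
\bibitem{L} G.~Lusztig, Introduction to quantum groups. Birkh\"auser, 1993.
\bibitem{Ma} O.~Mathieu, Filtrations of $G$-modules. Ann. Sci. \'Ec. Norm. Sup\'er. 23 (1990).
\bibitem{MR} C.~Mautner, S.~Riche, On the exotic t-structure in positive characteristic. Int. Math. Res. Not. 2016.
\bibitem{Pr} O.~Propp, Cohomological boundedness of twisted coherent Springer sheaves. arXiv:2602.17927.
\bibitem{RH} S.~Ryom-Hansen, A $q$-analogue of Kempf's vanishing theorem. Mosc. Math. J. 3 (2003).
\bibitem{T2} T.~Tanisaki, Differential operators on quantized flag manifolds at roots of unity II. arXiv:1101.5848.
\bibitem{T3} T.~Tanisaki, Differential operators on quantized flag manifolds at roots of unity III. arXiv:2006.11491.
\bibitem{T4} T.~Tanisaki, Quantized flag manifolds and non-restricted modules over quantum groups at roots of unity. arXiv:2109.03319.
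\bibitem{TK} T.~Tanisaki, The Koszul complex and a certain induced module for a quantum group. arXiv:2212.12625.
\bibitem{Wo} D.~Woodcock, Schur algebras and global bases: new proofs of old vanishing theorems. J. Algebra 191 (1997).
\end{thebibliography}
\end{document}
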